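\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\PP}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\area}{\mathfrak m}
\newcommand{\vt}{\vartheta}
\newcommand{\ee}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{The monochromatic three-arm exponent for critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponent for three disjoint arms of the same colour in critical site percolation on the triangular lattice. It equals $\frac23+\theta+\frac13\theta^2$, where $\theta$ is obtained from the unique solution of an explicit integral equation on the line; numerically the exponent is $0.7693$. Colour switching turns the three arms into a condition on the order in which two interfaces visit their common points. For this condition we build a martingale observable as an integral, with a weight that solves a Baxter equation.
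\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Arm exponents measure how unlikely it is that a thick annulus is crossed by several disjoint paths in critical planar percolation. On the triangular lattice most of them are known through Schramm--Loewner evolution (SLE). The exponent for $k\ge2$ arms that are not all of one colour is $(k^2-1)/12$ \cite{ADA,SW}, and the one-arm exponent is $5/48$ \cite{LSW}. The \emph{monochromatic} exponents $\xi_k$, $k\ge 2$, are harder, because no interface runs between two arms of the same colour. Beffara and Nolin \cite{BN} proved that $\xi_k$ exists and lies strictly between the polychromatic exponents for $k$ and $k+1$ arms.

The backbone exponent $\xi_2$ was described as an eigenvalue in \cite[Appendix B]{LSW}. Two decades later Nolin, Qian, Sun and Zhuang \cite{NQSZ} showed, using Liouville quantum gravity (LQG), that it is the root in $(\frac14,\frac23)$ of
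\begin{equation}\label{backbone}
\sin\frac{2\pi x}{3}+\frac{\sqrt3}{4}\,x=0,\qquad x=\sqrt{12\xi_2+1}.
\end{equation}
Miller and Werner \cite{MW} recently explained how to recover \eqref{backbone} by solving the eigenvalue problem of \cite{LSW}. For $k\ge3$ we know of no exact result, rigorous or not. For $\xi_3$ one has the bounds $\frac23<\xi_3<\frac54$ and a transfer matrix estimate close to $0.77$ \cite{JZ}. In this paper we determine $\xi_3$.

Our method resembles the one by which Lenells and Viklund \cite{LV} computed observables for two interacting SLE curves. It has three steps.
\begin{enumerate}
\item Take elementary functions on which the generator acts explicitly, and integrate them over an auxiliary variable. The result is called a screening integral.
\item Show that the integral is a local martingale with the required size and sign. This fixes the remaining freedom, in our case the degree of homogeneity.
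\item Identify the probabilistic quantity by optional stopping. No regularity of that quantity has to be known beforehand.
\end{enumerate}
In \cite{LV} the generator turns the integrand into a total derivative. Our generator is non-local, and it produces a total \emph{difference}. The screening weight must therefore solve a difference equation, which turns out to be a Baxter equation \cite{Bax}.

\subsection{From three arms to two interfaces}
To apply the method we need a Markov process with few variables. We choose two of the arms in an extremal way and reverse the colours on one side of them. This produces two interfaces. A third arm exists essentially when the common points of the interfaces are visited in a certain interlaced order. In quantum time these points form two independent planar subordinators, and the interlacing is tested by a Markov process in a quadrant.

Colour switching goes back to \cite{ADA}, and the use of LQG for monochromatic arms to \cite{NQSZ}. The subordinators come from \cite{DMS}, and our change of time is a KPZ argument in the spirit of \cite{DS,GHM}. Solving a Baxter equation through its Wronskian and a nonlinear integral equation is a known technique in integrable models \cite{Za,BT}.

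\subsection{Outline of the paper}
Section \ref{sec:main} states the theorem and three propositions that imply it. Section \ref{sec:prel} collects the results we quote and defines the Markov process. Section \ref{sec:screen} introduces the screening integral, Section \ref{sec:weight} constructs its weight, and Section \ref{sec:mart} proves that it is a local martingale and applies optional stopping. Colour switching is treated in Section \ref{sec:switch} and the change of time in Section \ref{sec:kpz}.

\section{Main results}\label{sec:main}

Colour the hexagons of the honeycomb lattice of mesh $\delta$ black or white, independently and with equal probabilities. Let $B_r$ be the closed disc of radius $r$ about $0$, and let $A_k^\delta(r)$ be the event that $k$ disjoint black paths cross $B_1\setminus B_r$. The exponent $\xi_k$ of \cite{BN} is characterized by the property that the lower and upper limits of $\PP(A_k^\delta(r))$ as $\delta\to0$ are both $r^{\xi_k+o(1)}$ as $r\to0$.

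\subsection{The three-arm exponent}
Throughout the paper $\alpha=2\pi/3$. Define
\[
G(y)=\frac23\Big(y\coth2\pi y+\frac{\sinh\alpha y}{\sqrt3\,\sinh 2\pi y}\Big),\qquad
G_0(y)=\frac23\Big(y\tanh2\pi y+\frac{\cosh\alpha y}{2\sqrt3\,\cosh 2\pi y}\Big).
\]

\begin{thm}[Monochromatic three-arm exponent]\label{thm:main}
The equation
\begin{equation}\label{TBA}
1-e^{-L(y)}=\Big(\frac{\sqrt3}{2\cosh\alpha y}\Big)^{3}\exp\Big(-\int_\R\big(G(y-x)-G_0(x)\big)L(x)\,dx\Big),\qquad y\in\R,
\end{equation}
has exactly one even, nonnegative, integrable solution $L$, and
\[
\xi_3=\frac23+\theta+\frac{\theta^2}{3},\qquad\text{where}\quad\theta=\frac1{2\pi}\int_\R L(y)\,dy .
\]
\end{thm}

\subsection{A covering problem}
Let $(\eta_1,\eta_2)$ be two-sided whole-plane SLE$_6$, viewed as two curves from $0$ to $\infty$. Let $\tau_j(r)$ be the first time at which $|\eta_j|=r$. A \emph{touch} is a pair of times $(s,t)$ with $\eta_1(s)=\eta_2(t)$. It is \emph{white} if $\eta_2$ meets the left side of $\eta_1$, and \emph{black} otherwise. We write $s(\cdot)$ and $t(\cdot)$ for the coordinates of a touch. Touches of one colour are visited in the same order by both curves. We say that
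\begin{align*}
&\text{a white touch $w$ \emph{covers} $(s,t)$ if $s<s(w)$ and $t>t(w)$,}\\
&\text{a black touch $b$ \emph{covers} $(s,t)$ if $s>s(b)$ and $t<t(b)$.}
\end{align*}
A set is covered if each of its points is covered by some touch. Let $Z(x,y)$ be the event that $[\tau_1(x),\tau_1(y)]\times[\tau_2(x),\tau_2(y)]$ is covered. It does not depend on the parametrization, and its probability is a function $P_E(y/x)$ of $y/x$.

\begin{prop}[Colour switching]\label{prop:switch}
As $R\to\infty$, $P_E(R)=R^{-(\xi_3-1/4)+o(1)}$.
\end{prop}

Now parametrize the curves by quantum natural time (Section \ref{sec:lqg}), and let $P_Q(T)$ be the probability that $[1,T]^2$ is covered.

\begin{prop}[Change of time]\label{prop:kpz}
As $T\to\infty$, $P_Q(T)=T^{-\vt_*+o(1)}$, where $\vt_*$ is the positive root of $\vt_*+\frac34\vt_*^2=\xi_3-\frac14$.
\end{prop}

\begin{prop}[Quantum exponent]\label{prop:exp}
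We have $\vt_*=\vt$, where $\vt:=(1+2\theta)/3$.
\end{prop}

Since $\frac14+\vt+\frac34\vt^2=\frac23+\theta+\frac13\theta^2$, these propositions and Lemma \ref{lem:TBA} prove Theorem~\ref{thm:main}.

\subsection{Remarks}
\begin{itemize}
\item Iterating \eqref{TBA} from $L=0$ converges geometrically and gives upper and lower bounds in turn. An ordinary, uncertified, numerical evaluation gives $\theta\approx0.0993$ and $\xi_3\approx0.7693$. We do not know whether $\theta$ satisfies an equation in elementary functions.
\item Let $\theta_k$ be defined as $\theta$, with the power $3$ in \eqref{TBA} replaced by $k$. We conjecture that $\xi_k=((k+2\theta_k)^2-1)/12$ for all $k$. Numerically $\theta_2\approx0.1489$, in agreement with \eqref{backbone}. Only the case $k=3$ is proved here.
\end{itemize}

\section{Preliminaries}\label{sec:prel}

The letter $C$ denotes positive constants that may change from line to line.

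\subsection{Percolation}
We use the following facts.

(P1) Prescribing the outer landing arcs of the arms changes an arm probability by at most a constant factor \cite[Theorem 11]{No}. In the limit $\delta\to0$, four polychromatic arms cross $B_r\setminus B_{r'}$ with probability $(r'/r)^{5/4+o(1)}$ \cite{SW}, and two with probability at most $C(r'/r)^{1/4}$ \cite{DGLZ}.

(P2) Fix distinct points $e_1,e_2$ on the boundary of the unit disc $\DD$. Colour the two boundary arcs $I_1$ black and $I_2$ white, so that the interface $\eta_1^\delta$ from $e_1$ has white on its left. Let $\eta_2^\delta$ be its reversal, started from $e_2$. A discrete touch is a pair of times at which the two curves run along the same hexagon, and it has the colour of that hexagon. The interface converges to chordal SLE$_6$ \cite{Sm,CN2}. The limit has no triple points and no double points on $\partial\DD$. Along a subsequence and in a suitable coupling, the curves stopped at $B_r$ converge almost surely, together with their sets of touches of each colour and their sets of visits to $I_1$ and $I_2$. These are the usual consequences of the six-arm and half-plane three-arm bounds; see \cite[Section 6]{CN1}. In particular a white and a black touch of the limit never share a coordinate.

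\subsection{Two-sided SLE}\label{sec:sle}
Consider a simply connected domain containing $0$, with two marked boundary points. Its SLE$_6$ Green's function is $\mathcal G=\Upsilon^{-1/4}S^{1/3}$. Here $\Upsilon$ is the conformal radius at $0$, and $S=\sin\pi\omega$, where $\omega$ is the harmonic measure of one boundary arc from $0$. If the domain contains $B_{2r}$, chordal SLE$_6$ hits $B_r$ with probability at most $Cr^{1/4}\mathcal G$ \cite{LW}.

Let $\PP^*$ be the law of two-sided radial SLE$_6$ in $\DD$ from $e_1$ to $e_2$ through $0$, regarded as two curves running towards $0$. It is reversible. Hence, if both curves are stopped on hitting $B_r$,
\begin{equation}\label{density}
d\PP^*/d\PP=\mathcal G_r/\mathcal G(\DD),
\end{equation}
where $\PP$ is the chordal law and $\mathcal G_r$ is the Green's function of the remaining domain with the tips marked. We set $\mathcal G_r=0$ if the curve misses $B_r$ or the tips are cut off from $0$.

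In two-sided whole-plane SLE$_6$, the curve $\eta_1$ is whole-plane SLE$_6(2)$, and $\eta_2$ is chordal SLE$_6$ from $0$ to $\infty$ in the complement of $\eta_1$. The pair is scale invariant and symmetric. Given both curves up to the times $\tau_j(x)$, the remainder is two-sided radial SLE$_6$ through $\infty$; see \cite[Section 2]{Zh} for these properties. If $S_x$ is the value of $S$ at these times, then
\begin{equation}\label{Smoment}
\E[S_x^{-1/3}]\le C .
\end{equation}
Indeed, apply \eqref{density} between the radii $x/100$ and $x$, and then the hitting estimate.

\subsection{Quantum time}\label{sec:lqg}
Let $\gamma=\sqrt{8/3}$. Let $\Phi$ be the field of a quantum cone of weight $8/3$, in the circle average embedding and independent of the curves. Inside $\DD$ it is a whole-plane Gaussian free field with mean zero on $\partial\DD$, minus $\frac2\gamma\log|z|$. Write $\area$ for its area measure, and parametrize the curves by quantum natural time. We need three consequences of \cite[Theorems 1.15, 1.17 and 1.18]{DMS}.

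(Q1) The bubbles cut off by $\eta_1$ form a Poisson process. The mean number with area above $A$ cut off by time $t$ is $CtA^{-3/4}$.

(Q2) The domain of $\eta_2$ is a quantum wedge of weight $2$. On each of its two sides, the time at which $\eta_1$ passes the point at quantum distance $\ell$ from $0$ is a $2/3$-stable subordinator in $\ell$. The two subordinators and the wedge are independent.

(Q3) The changes of left and right boundary length caused by $\eta_2$ are independent $3/2$-stable processes without upward jumps.

\begin{lemma}\label{lem:sub}
After the clock of $\eta_1$ is multiplied by a constant, the white and the black touches are the closed ranges of two independent planar subordinators with Laplace exponent
\begin{equation}\label{K}
K(a,b)=\frac{a-b}{a^{2/3}-b^{2/3}}=\frac{a^{4/3}+(ab)^{2/3}+b^{4/3}}{a+b}.
\end{equation}
\end{lemma}

\begin{proof}
The curve $\eta_2$ hits a side of its domain at distance $\ell$ at time $t$ exactly when the corresponding process in (Q3) reaches a new minimum $-\ell$. These pairs $(\ell,t)$ form the range of the descending ladder process. Its Laplace exponent is $(b-\beta^{3/2})/(b^{2/3}-\beta)$ \cite[Theorem VII.4]{Be}. Composing with the subordinator in (Q2) replaces $\beta$ by $a^{2/3}$.
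\end{proof}

In particular the touches are scale invariant. Let $\nu(dj)$, $j=(j_1,j_2)$, be the L\'evy measure; it is symmetric in $j_1,j_2$. Inverting $1/K$ shows that the potential measure is $U(ds\,dt)=C(s+t)^{-5/3}ds\,dt$. We have $K(a,0)=a^{1/3}$ and $K(1,b)-K(1,0)=O(b^{2/3})$ as $b\to0$. By scaling it follows that
\begin{equation}\label{nu}
\nu(j_1>x)=Cx^{-1/3},\qquad\int_{j_1<x}(j_1+j_2)^\sigma\,\nu(dj)=C_\sigma x^{\sigma-1/3}\quad(\tfrac13<\sigma<\tfrac23).
\end{equation}

\subsection{A Markov process in the quadrant}\label{sec:markov}
Suppose the black and white subordinators are at points $b$ and $w$ with
\[
g_1=s(w)-s(b)>0,\qquad g_2=t(b)-t(w)>0 .
\]
We let $b$ run in its own time $\ell$, and we move $w$ only when forced. If $b$ is about to make a jump $j$ with $j_1\ge g_1$, we first advance $w$ to the first white touch $w'$ with $s(w')>s(b)+j_1$. If $t(w')<t(b)$, the jump is made. Otherwise the process is killed. This defines a Markov process $g(\ell)$ in $(0,\infty)^2$. We call its lifetime $\zeta$ and its generator $\mathcal A$. Two independent $1/3$-stable subordinators started apart have disjoint ranges, so only finitely many moves are forced in a bounded time.

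Let $V$ be the total gain in $s$ of the white subordinator before its gain in $t$ exceeds $g_2$. A jump is fatal if and only if $j_1>g_1+V$. The law of $V/g_2$ is fixed, and the formula for $U$ gives $\PP(V>xg_2)\le Cx^{-2/3}$. So the killing rate is at least $|g|^{-1/3}/C$.

\begin{lemma}\label{lem:cover}
Let the process start from $(b_0,w_0)$.
\begin{enumerate}
\item[(a)] While it is alive, every $(s,t)$ with $s>s(b_0)$ and $t>t(w_0)$ is covered, unless $s\ge s(w)$ and $t\ge t(b)$.
\item[(b)] If it is killed in the state $(b,w)$, the point $(s(w)+V,\,t(b))$ is not covered.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds at the start. When $w$ or $b$ moves, the new touch covers the points that leave the excluded quadrant. In (b), white touches with $t<t(b)$ have $s\le s(w)+V$. Black touches with $t>t(b)$ come after the fatal jump, so they have $s>s(w)+V$.
\end{proof}

\section{Martingale observables as screening integrals}\label{sec:screen}

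\subsection{Screening}
Our elementary functions are $e_\mu(g)=e^{-\mu_1g_1-\mu_2g_2}$, $\mu\in[0,\infty)^2$. For $x>0$ put
\[
k_{\mu,\mu'}(x)=\int\big(e^{-\mu x}-e^{-\mu(x-j_1)-\mu'j_2}1_{j_1<x}\big)\,\nu(dj).
\]
Integrating in $x$ first gives
\begin{equation}\label{laplacek}
\int_0^\infty e^{-\lambda x}k_{\mu,\mu'}(x)\,dx=\frac{K(\lambda,\mu')}{\lambda+\mu}.
\end{equation}

\begin{lemma}\label{lem:gen}
We have
\[
\mathcal Ae_\mu(g)=-\iint_{t<g_2}k_{\mu_1,\mu_2}(g_1+s)\,k_{\mu_2,\mu_1}(g_2-t)\,U(ds\,dt).
\]
\end{lemma}

\begin{proof}
Fix a black jump $j$, and set $a_j(x)=e^{-\mu_1(x-j_1)-\mu_2j_2}1_{j_1<x}-e^{-\mu_1x}$. Let the white subordinator alone move the state, to $(g_1+s,g_2-t)$, and kill it when $t\ge g_2$. Consider the bounded function $\phi(g)=a_j(g_1)e^{-\mu_2g_2}$ along this motion. For $x,y>0$,
\[
a_j(x+y)=e^{-\mu_1y}a_j(x)+e^{-\mu_1(x+y-j_1)-\mu_2j_2}1_{x\le j_1<x+y}.
\]
The first term, together with the killing, makes $\phi$ change at rate $-a_j(g_1)k_{\mu_2,\mu_1}(g_2)$. The second term contributes at most once, namely when a forced move is completed without killing. It then equals the value of $e_\mu$ after the jump $j$; call this contribution $\Lambda_j$. Since $\phi$ ends at $0$, Dynkin's formula gives
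\[
\phi(g)+\E[\Lambda_j]=\iint_{t<g_2}a_j(g_1+s)\,k_{\mu_2,\mu_1}(g_2-t)\,U(ds\,dt).
\]
The left side is the expected change of $e_\mu$ caused by the jump $j$. Now integrate against $\nu(dj)$.
\end{proof}

We look for an observable of degree $\vt$ of the form
\begin{equation}\label{h}
h(g)=\int_\R\big(e^{\pi y}g_1+e^{-\pi y}g_2\big)^{\vt}\rho(y)\,dy=\int(1-e_\mu(g))\,\Pi(d\mu).
\end{equation}
Here $\mu=(re^{\pi y},re^{-\pi y})$ and $\Pi(d\mu)=Cr^{-1-\vt}dr\,\rho(y)\,dy$, and $y$ is the screening variable. By Lemma~\ref{lem:gen} and \eqref{laplacek}, we will have $\mathcal Ah=0$ provided that, for all $\lambda_1,\lambda_2>0$,
\begin{equation}\label{star}
\int\Big(\frac{K(\lambda_1,\mu_2)}{\lambda_1+\mu_1}\,\frac{K(\lambda_2,\mu_1)}{\lambda_2+\mu_2}-(\lambda_1\lambda_2)^{-2/3}\Big)\,\Pi(d\mu)=0 .
\end{equation}

\subsection{Prediction of the weight}
This paragraph is motivation and is not used in the proofs. The Mellin transform turns \eqref{star} into a five-term recurrence. The recurrence is a product of two three-term operators, and these are transfer matrices of a non-compact XXZ chain with two sites at $q=e^{i\alpha}$. It is natural to ask that one of the factors annihilate the weight. Up to an elementary factor, the resulting equation is the Baxter equation for \emph{three} sites. Such a change in the number of sites is typical of the lattice supersymmetry at this value of $q$ \cite{YF}. Writing the Wronskian of two solutions, as in \cite{Za,BT}, then leads to \eqref{TBA}.

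\section{The screening weight}\label{sec:weight}

\begin{lemma}\label{lem:TBA}
Equation \eqref{TBA} has a unique even, nonnegative, integrable solution, and $0<\theta<\frac12$.
\end{lemma}

\begin{proof}
Put $\hat g(\omega)=1/(8\pi\sinh\frac{3\omega}4\sinh\frac\omega4)$. Use the identity
\[
\frac{3}{\sinh3v\,\sinh v}=\frac1{\sinh^{2}v}-\frac4{2\cosh2v+1}
\]
and the standard Fourier transforms of the two terms on the right. This gives
\begin{equation}\label{Gfourier}
G(y)=G(0)+\int_\R(1-\cos\omega y)\,\hat g(\omega)\,d\omega,\qquad|\im y|<1 .
\end{equation}
Also $G_0(y)=\re G(y+\frac i4)$ for real $y$. Hence $G''$ and $G-G_0$ are the Fourier transforms of positive multiples of
\[
\frac{\omega}{\sinh\frac{3\omega}4}\cdot\frac{\omega}{\sinh\frac\omega4}\qquad\text{and}\qquad\frac{\sinh\frac\omega4}{\sinh\frac{3\omega}4}\cdot\frac1{\cosh^2\frac\omega8},
\]
respectively. Each factor is positive and has a positive Fourier transform. So $G$ is convex with $|G'|\le\frac23$, and $0\le G-G_0\le G(0)-G_0(0)<\frac1{20}$. For even $L$ the kernel in \eqref{TBA} may be replaced by
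\[
\tfrac12\big(G(y-x)+G(y+x)\big)-G_0(x)\in\big[0,\tfrac1{20}+\tfrac23|y|\big].
\]

Let $Y_0=(\sqrt3/(2\cosh\alpha y))^3$. Then $Y_0/(1-Y_0)\le2/\cosh^2\alpha y$. Solving \eqref{TBA} for the $L$ on the left defines an order-reversing map of the even nonnegative functions in $L^1(\R)$. Its Lipschitz constant is at most
\[
\int_\R\frac{2}{\cosh^2\alpha y}\Big(\frac1{20}+\frac23|y|\Big)dy=\frac1{5\alpha}+\frac{8\log2}{3\alpha^2}<0.52 .
\]
So it has a unique fixed point. Finally $0<L\le2/\cosh^2\alpha y$, whence $0<\theta\le3/\pi^2$.
\end{proof}

Thus $\frac13<\vt<\frac23$. From now on we write $[u]=\sin\alpha u$ and $c=\cos\alpha\theta$.

\begin{lemma}[Baxter equation]\label{lem:Q}
There is an even function $Q$, holomorphic and zero-free near the strip $|\re u|\le\frac54$ and positive on $i\R$, such that for $|\re u|\le\frac14$
\begin{equation}\label{baxter}
[u+\tfrac12]^3Q(u+1)+[u-\tfrac12]^3Q(u-1)=-2c\,[u-\tfrac12][u][u+\tfrac12]\,Q(u).
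\end{equation}
Moreover, for every $\kappa<2\alpha$, uniformly in the strip,
\begin{equation}\label{Qasy}
\log Q(u)=-i\alpha\theta u+\mathrm{const}+O(e^{-\kappa\im u}),\qquad\im u\to+\infty .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{TBA}, $L$ is holomorphic and $O(e^{-3\alpha|y|})$ in a thin strip about $\R$. So $\hat L(\omega)=\int L(y)e^{i\omega y}dy$ is holomorphic for $|\im\omega|<3\alpha$ and decays exponentially in $\re\omega$. Define
\[
\log Q(u)=\frac1{8\pi}\int_\R\frac{\hat L(0)-\hat L(\omega)\cosh\omega u}{\sinh\frac{3\omega}4\,\sinh\frac\omega2}\,d\omega .
\]
The poles of the denominator nearest to $0$ are $\pm2\alpha i$, and $\hat L(0)=2\pi\theta$. Shifting the contour therefore gives \eqref{Qasy}.

Let $X(u)=Q(u+\frac14)Q(u-\frac14)$. Fourier inversion gives $Q(iy+\frac54)Q(iy-\frac54)=X(iy)e^{-L(y)}$. By \eqref{Gfourier}, $\log X(iy)=\mathrm{const}+\int G(y-x)L(x)\,dx$ for $|\im y|<1$. Since $\cos\frac\alpha4=\frac{\sqrt3}2$, equation \eqref{TBA} becomes the Wronskian relation
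\begin{equation}\label{wronskian}
Q(u+\tfrac54)Q(u-\tfrac54)-Q(u+\tfrac14)Q(u-\tfrac14)=-\frac{X(\frac14)\cos^3\frac\alpha4}{\cos^3\alpha u},\qquad u\in i\R .
\end{equation}
Solving for $Q(u+\frac54)$ continues $Q$ meromorphically to $|\re u|<\frac94$, and \eqref{wronskian} then holds for $|\re u|<1$. The only poles of $Q$ are at $\pm2$, and they have order at most three. The asymptotics \eqref{Qasy} extend, with error $o(1)$, to $|\re u|\le\frac74$. Taking $u=\frac14$ in \eqref{wronskian} gives $Q(\frac32)=0$.

Let $\mathsf t(u)$ be the left side of \eqref{baxter} divided by $Q(u)$. It is odd, and it is holomorphic for $|\re u|<\frac54$ because $[\frac32]=0$ cancels the poles. Put $f_\pm(v)=Q(v\pm\frac34)$. Multiply \eqref{wronskian} by $\cos^3\alpha u$ and equate the results at $u=v+\frac12$ and $u=v-\frac12$. This shows that
\[
\frac{\cos^3\alpha(v+\frac12)\,f(v+1)+\cos^3\alpha(v-\frac12)\,f(v-1)}{f(v)}
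\]
is the same for $f=f_+$ and $f=f_-$. In other words $\mathsf t(v+\frac34)=-\mathsf t(v-\frac34)$. So $\mathsf t$ is entire with antiperiod $\frac32$, and it is $O(e^{3\alpha|\im u|})$. Being odd, it is a linear combination of $[u]$ and $[u]^3$. It vanishes at $u=\frac12$ since $Q(\frac32)=0$. Hence it is a multiple of $[u-\frac12][u][u+\frac12]$. Letting $\im u\to\infty$ shows that the factor is $2\cos\alpha(\theta+\frac32)=-2c$.
\end{proof}

We take as our weight
\begin{equation}\label{rho}
\rho(y)=\frac{Q(iy)\,\sinh\pi y}{\sinh\alpha y\,\cosh^2\pi y}.
\end{equation}
It is positive and even. Since $\alpha(\theta-1)=\pi(\vt-1)$, it is comparable to $e^{-\pi(2-\vt)|y|}$. So \eqref{h} converges, $h$ is smooth in the open quadrant, and
\begin{equation}\label{hsize}
|g|^\vt/C\le h(g)\le C|g|^\vt .
\end{equation}

\section{The quantum exponent}\label{sec:mart}

\subsection{The screening identity}

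\begin{lemma}\label{lem:star}
With the weight \eqref{rho}, the identity \eqref{star} holds.
\end{lemma}

\begin{proof}
\emph{Step 1: Mellin transform.} Let
\[
F_1=\frac{K(\lambda_1,\mu_2)}{\lambda_1+\mu_1}-\lambda_1^{-2/3},\qquad F_2=\frac{K(\lambda_2,\mu_1)}{\lambda_2+\mu_2}-\lambda_2^{-2/3}.
\]
The integrand in \eqref{star} is $F_1F_2+\lambda_2^{-2/3}F_1+\lambda_1^{-2/3}F_2$. By the second formula in \eqref{K}, for $\frac23<\re z<\frac43$,
\begin{equation}\label{m}
m(z;\mu_1,\mu_2):=\int_0^\infty\lambda_1^{z-1}F_1\,d\lambda_1=\sum_{n=0}^2\frac{\pi\,\mu_2^{(4-2n)/3}}{\sin\pi(z+\frac{2n}3)}\cdot\frac{\mu_1^{z+2n/3-1}-\mu_2^{z+2n/3-1}}{\mu_2-\mu_1}.
\end{equation}
Indeed, without the subtracted term this is Euler's integral for $0<\re z<\frac23$, and the subtraction continues it past the pole at $\frac23$. Carrying out the integral over $r$, we find that $\int F_1F_2\,d\Pi$, at $\lambda_2=1$, has Mellin transform in $\lambda_1$ proportional to
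\[
M=\int_\R\rho(y)\,m(z_1;e^{\pi y},e^{-\pi y})\,m(z_2;e^{-\pi y},e^{\pi y})\,dy,\qquad z_1+z_2=\tfrac43+\vt .
\]
All integrals converge absolutely when $\re z_1=\re z_2$. The function $M$ is meromorphic for $|\re(z_1-z_2)|<\frac43-\vt$. Similarly $\int F_1\,d\Pi$ is a power of $\lambda_1$ times $\int\rho(y)\,m(\frac23+\vt;e^{\pi y},e^{-\pi y})\,dy$. Up to sign, this is the residue of $M$ at $z_2=\frac23$. The same applies to $F_2$. So it is enough to prove that $M=0$.

Put $x_i=\pi(z_i+\frac23)$, $D=x_1-x_2$ and $D_0=\pi+\alpha\theta$. Then $x_1+x_2=3\pi+\alpha\theta$. For $a\in\{-1,0,1\}$ let
\[
S_a=\sin(x_1+a\alpha),\quad R_a=\sin(x_2+a\alpha),\quad S^a=\prod_{n\ne a}S_n,\quad R^a=\prod_{n\ne a}R_n .
\]
We have $S^a=S_a^2-\frac34$ and $\sum_aS^a=-\frac34$, and likewise for $R$. Define
\[
f(y)=\frac{\rho(y)}{\sinh^2\pi y},\qquad\Psi(D)=\int_{\R+i0}f(y)\cosh Dy\,dy,\qquad|\re D|<\pi(4-\vt).
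\]
Insert \eqref{m} into $M$ and multiply out. The factor that multiplies $f$ vanishes to second order at $y=0$, so the contour may be moved to $\R+i0$. Using that $f$ is even, we find that $M\prod_aS_aR_a$ is a constant times
\begin{equation}\label{N}
N(D)=\sum_{a,b}S^aR^b\,\Psi(D+2\alpha(a-b))+\frac9{16}\Psi(D)+\frac34\sum_a(S^a+R^a)\,\Psi(D_0+2a\alpha).
\end{equation}

\emph{Step 2: the difference equation.} We have $[u\pm1]=-[u\mp\frac12]$. Hence \eqref{baxter} says that $\varphi=Q/[u]$ solves $[u+\frac12]^2\varphi(u+1)+[u-\frac12]^2\varphi(u-1)=2c[u]^2\varphi(u)$. The remaining factor of $f$ changes sign under $y\mapsto y\pm i$. Therefore
\[
\sum_\pm\sinh^2\alpha(y\pm\tfrac i2)\,f(y\pm i)+2c\,\sinh^2(\alpha y)\,f(y)=0 .
\]
Multiply by $e^{Dy}$ and integrate along $\R+i0$. Change variables in the first two terms, and move their contours back to $\R+i0$. The double poles of $f$ at $\pm\frac i2$ are cancelled by the coefficients. The simple pole at $i$ contributes a constant, and the double pole at $0$ contributes $e^{iD}$ times a linear function of $D$. Define
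\[
\mathcal D_\beta\Psi(D)=\frac12\sum_\pm\big(\cos(D\pm\alpha)+c\big)\Psi(D\pm2\alpha)-(\cos D+\beta)\Psi(D).
\]
Taking even parts in $D$, we obtain
\begin{equation}\label{source}
\mathcal D_c\Psi\in\operatorname{span}\{1,\cos D,D\sin D\}.
\end{equation}

\emph{Step 3: factorization.} The first two terms of \eqref{N} add up to $\mathcal D_{-c/2}\mathcal D_c\Psi$. To check this, write $C_n=\cos(D+n\alpha)$ and use $2S_aR_b=C_{a-b}+\cos(\alpha\theta+(a+b)\alpha)$. On both sides the coefficients of $\Psi(D\pm4\alpha)$, $\Psi(D\pm2\alpha)$ and $\Psi(D)$ are then
\[
\tfrac14(C_{\pm1}+c)(C_0+c),\qquad\tfrac12(C_{\pm1}+c)(C_{\pm1}-\tfrac c2),\qquad\tfrac34C_0^2+\tfrac38 .
\]
The operator $\mathcal D_{-c/2}$ sends $1$, $\cos D$ and $D\sin D$ to
\[
\tfrac32(c-\cos D),\qquad-\tfrac34,\qquad\tfrac{\sqrt3}2\alpha\,(1-2c\cos D).
\]
Also $S^a+R^a=-\frac12+\cos D\cos(\alpha\theta+2a\alpha)$. So \eqref{source} implies that $N(D)=N_0+N_1\cos D$ for some constants $N_0$ and $N_1$.

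\emph{Step 4: two zeros.} By \eqref{Qasy}, $f(y)=Ce^{-\pi(4-\vt)y}(1+O(e^{-\kappa y}))$ as $y\to\infty$, for every $\kappa<2\alpha$. So $\Psi$ continues to $|\re D|<\pi(4-\vt)+2\alpha$. Its only poles there are $\pm\pi(4-\vt)=\pm(\frac{11\pi}3-\alpha\theta)$. Since $0<\theta<\frac12$, every term of \eqref{N} is regular at $D=D_0+2n\alpha$ for $n=0$ and $n=-1$. At such a point $x_2=\pi-n\alpha$. Thus $R^n=-\frac34$, and the other two $R^b$ vanish. The first two terms of \eqref{N} become
\[
-\frac34\sum_aS^a\Psi(D_0+2a\alpha)+\frac9{16}\Psi(D_0+2n\alpha),
\]
which is minus the third. So $N$ vanishes at both points. There $\cos D$ equals $-\cos\alpha\theta$ and $-\cos(\alpha\theta+\alpha)$, and these are different. Hence $N\equiv0$.
\end{proof}

\begin{rem}
With one subordinator in place of two there is no screening variable. The analogue of \eqref{star} is then $m(\frac23+\vt;1,1)=0$. By \eqref{m} this is the backbone equation \eqref{backbone}, with $x=1+3\vt$.
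\end{rem}

\begin{lemma}[Martingale observable]\label{lem:mart}
The process $h(g(\ell))1_{\ell<\zeta}$ is a local martingale.
\end{lemma}

\begin{proof}
Fix $\sigma\in(\vt,\frac23)$. Splitting the integral that defines $k$ at $j_1=x/2$, respectively at $j_1=x$, and using \eqref{nu}, we get
\[
|k_{\mu,\mu'}(x)|\le C\big(x^{-1/3}+(\mu')^{1/3}e^{-\mu x/2}\big),\qquad|k_{\mu,\mu'}(x)-k_{0,0}(x)|\le C(\mu+\mu')^\sigma x^{\sigma-1/3}.
\]
Since $\frac13<\vt<\sigma$, the function $\min(|\mu|^\sigma,|\mu|^{1/3})$ is $\Pi$-integrable. Use the first bound for $|\mu|>1$ and the second for $|\mu|\le1$. It follows that
\[
H(g)=\int\big(k_{\mu_1,\mu_2}(g_1)k_{\mu_2,\mu_1}(g_2)-k_{0,0}(g_1)k_{0,0}(g_2)\big)\,\Pi(d\mu)
\]
converges absolutely, with the bound $C(g_1g_2)^{-1/3}(1+g_1)^\sigma(1+g_2)^\sigma$. By \eqref{laplacek} and Lemma~\ref{lem:star}, the Laplace transform of $H$ vanishes. So $H=0$ almost everywhere. The same bound justifies Fubini's theorem in Lemma \ref{lem:gen}, which gives
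\[
\mathcal Ah(g)=\iint_{t<g_2}H(g_1+s,g_2-t)\,U(ds\,dt)=0 .
\]
The process $g$ is a sum of its jumps. By \eqref{nu}, \eqref{hsize} and the tail of $V$, the absolute jumps of $h(g)$ accumulate at a locally bounded rate. The compensation formula now gives the claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exp}}
By Lemma \ref{lem:mart} and \eqref{hsize}, $\PP(\sup_{\ell<\zeta}|g|>R)\le C|g(0)|^\vt R^{-\vt}$. In view of the lower bound on the killing rate, $\zeta<\infty$ almost surely.

We first show that $\vt_*\ge\vt$. Translate the white touches by $(1,0)$ and the black ones by $(0,1)$; this enlarges the covered set. Start the process from $w_0=(1,0)$ and $b_0=(0,1)$, and let $(s^*,t^*)$ be the point in Lemma~\ref{lem:cover}(b). Both coordinates are at least $1$, so $P_Q(T)\le\PP(\max(s^*,t^*)>T)$.

Now $s^*$ is the sum of $\min(j_1,g_1+V)$ over all black jumps, the fatal one included. Also $t^*-1$ is the sum of $j_2$ over the jumps with $j_1<g_1+V$. Fix $\sigma\in(\frac13,\vt)$. By subadditivity of $x^\sigma$, the compensation formula and \eqref{nu},
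\[
\E\big[(s^*)^\sigma+(t^*)^\sigma\big]\le1+C\,\E\int_0^\zeta(g_1+V)^{\sigma-1/3}d\ell\le1+C\,\E\int_0^\zeta|g|^{\sigma-1/3}d\ell .
\]
The killing rate is at least $|g|^{-1/3}/C$. So the last expectation is at most $C\,\E|g(\zeta-)|^\sigma$, which is finite. Hence $P_Q(T)\le CT^{-\sigma}$, and $\vt_*\ge\vt$.

Suppose now that $\vt_*>\vt$. Run both subordinators from the origin for one unit of their own time. With positive probability they reach points $b_0,w_0\in(0,1)^2$ with $g_1,g_2>0$. Start the process there, and let $X=\sup_{\ell<\zeta}\max(s(w),t(b))$. By Lemma \ref{lem:cover}(a), $[1,T]^2$ is covered if $X>T$. So $\E[X^\vt]<\infty$ for almost every such starting state. Since $|g|\le2X$, the local martingale of Lemma \ref{lem:mart} is then dominated by an integrable variable. It ends at $0$, so $h(g(0))=0$. This contradicts \eqref{hsize}. \qed

\section{Colour switching: Proof of Proposition \ref{prop:switch}}\label{sec:switch}

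\subsection{The minimal pair}
We use the setting of (P2), and let $\Omega$ be the set of hexagons in $\DD\setminus B_r$. A \emph{pair} in a colouring $\omega$ of $\Omega$ consists of disjoint black paths $\Gamma_1,\Gamma_2$ that join $I_1,I_2$ to $B_r$. It divides $\Omega$ into two strips. The strip $\mathcal S_j$ lies to the left of $\Gamma_j$ and has $e_j$ on its boundary. The pair is \emph{tight} if each $\Gamma_j$ is the leftmost black path from $I_j$ to $B_r$ that avoids the other one. For a tight pair, let $\tilde\omega$ be obtained from $\omega$ by reversing the colours on $\mathcal S_2\cup\Gamma_2$.

\begin{lemma}\label{lem:bij}
The map $(\omega,\Gamma)\mapsto\tilde\omega$ is a bijection from the colourings with a marked tight pair onto the colourings in which $\eta_1^\delta$ and $\eta_2^\delta$ reach $B_r$.
\end{lemma}

\begin{proof}
Whether $\Gamma_j$ is leftmost depends only on the colours in $\mathcal S_j\cup\Gamma_j$. So in $\tilde\omega$ the path $\Gamma_1$ is the leftmost black crossing that avoids $\Gamma_2$, and $\Gamma_2$ is the leftmost white crossing that avoids $\Gamma_1$. Then $\eta_j^\delta$ runs through $\mathcal S_j$ to $B_r$, and $\Gamma_j$ is its right boundary. Conversely, the right boundaries of two interfaces that reach $B_r$ have this property.
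\end{proof}

The curve $\eta^\delta_j$ visits all hexagons of $\Gamma_j$, in their order. White touches take place at the hexagons of $\Gamma_2$ visited by $\eta_1^\delta$, and black touches at those of $\Gamma_1$ visited by $\eta_2^\delta$. Call two such hexagons $p\in\Gamma_2$ and $q\in\Gamma_1$ \emph{reversed} if $\eta_1^\delta$ reaches $p$ before $q$, while $\eta_2^\delta$ reaches $q$ before $p$.

On the universal cover of $\Omega$ a pair becomes a periodic sequence $(\Gamma_j)_{j\in\mathbb Z}$. The left envelope of two such sequences is again one. So if $\omega$ has a pair, it has a leftmost one. We call it the \emph{minimal} pair; it is tight.

\begin{lemma}\label{lem:min}
A tight pair is minimal if and only if there are no reversed hexagons.
\end{lemma}

\begin{proof}
Let $p,q$ be reversed. Follow the black side of $\eta_1^\delta$ backwards from its first visit to $p$. This gives a black path in $\mathcal S_1$ from a hexagon $y_1\in\Gamma_1\cup I_1$ to $p$, with $y_1$ strictly before $q$. In the same way $\omega$ has a black path in $\mathcal S_2$ from some $y_2$ strictly before $p$ to $q$. Follow $\Gamma_1$ to $y_1$, cross to $p$ and continue along $\Gamma_2$. Follow $\Gamma_2$ to $y_2$, cross to $q$ and continue along $\Gamma_1$. This is a pair further to the left.

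Conversely, let the minimal pair $\Gamma'$ differ from $\Gamma$. By tightness, each excursion of $\Gamma_j'$ to the left of $\Gamma_j$ meets $\Gamma_{j-1}$. If there is such an excursion, then $\Gamma'_{j-1}\ne\Gamma_{j-1}$. So there is one for every $j$. Let $x_j$ be the first hexagon of $\Gamma_j$ that lies on $\Gamma'_{j+1}$. It is not on $\Gamma_j'$. Hence an excursion of $\Gamma'_j$ leaves $\Gamma_j\cup I_j$ before $x_j$, and first meets $\Gamma_{j-1}$ at a hexagon $\tilde x_{j-1}$ equal to or after $x_{j-1}$. This black path crosses $\mathcal S_j$. It forces $\eta_j^\delta$ to visit $\tilde x_{j-1}$ before reaching $x_j$, and hence before reaching $\tilde x_j$. Thus $\tilde x_2$ and $\tilde x_1$ are reversed.
\end{proof}

In the disc, $\tau_j(r)$ will denote the time at which $\eta_j$ hits $B_r$.

\subsection{The upper bound}
For $r'<r$ let $\mathcal Z_{r'}$ be the following event. The curves reach $B_{r'}$, and when they are stopped there, each $(s,t)\in[0,\tau_1(r)]\times[0,\tau_2(r)]$ satisfies one of three conditions:
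\begin{enumerate}
\item[(i)] $(s,t)$ is covered;
\item[(ii)] $\eta_1$ visits $I_2$ after time $s$;
\item[(iii)] $\eta_2$ visits $I_1$ after time $t$.
\end{enumerate}
Suppose that $\mathcal Z_{r'}$ holds for the limit in (P2), and let $(\omega,\Gamma)$ correspond to the discrete colouring under Lemma \ref{lem:bij}. We claim that for small $\delta$ the pair $\Gamma$ is minimal and $\omega\in A_3^\delta(r)$.

If $\Gamma$ is not minimal along a subsequence, Lemma \ref{lem:min} gives limiting touches $w,b$ with $s(w)<s(b)$ and $t(w)>t(b)$. The point $w$ is not covered, because the touches of each colour are ordered. Also $\eta_1$ cannot visit $I_2$ after $w$, and $\eta_2$ cannot visit $I_1$ after $b$. So $w$ violates $\mathcal Z_{r'}$.

Suppose that $\omega\notin A_3^\delta(r)$ along a subsequence. By Menger's theorem there is a circuit around $B_r$ that is white except at two hexagons $q\in\Gamma_1$ and $p\in\Gamma_2$. In $\tilde\omega$ its half in $\mathcal S_1$ is white and its half in $\mathcal S_2$ is black. Let $s$ be the time at which $\eta_1^\delta$ passes between $q$ and the white half. Let $t$ be the time at which $\eta_2^\delta$ passes between $p$ and the black half. Then a white path in $\Omega$ joins $\eta_1^\delta(s)$ to $\eta_2^\delta(t)$, and it meets $\Gamma_2$ only at $p$. A visit of $\eta^\delta_1$ to $I_2$ after time $s$ would block this path. If a white touch covers $(s,t)$, the path must pass through the hexagon of that touch, which lies on $\Gamma_2$ and so equals $p$. As there are no triple points in the limit, that touch has second coordinate $t-o(1)$. The black path is treated in the same way. Hence a limit point of $(s,t)$ satisfies none of (i)--(iii). This proves the claim.

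A colouring has at most one minimal pair. By Lemma \ref{lem:bij}, independence and (P1),
\[
\PP(\mathcal Z_{r'})\le C(r'/r)^{1/4}\limsup_{\delta\to0}\PP(A_3^\delta(r)).
\]
Since $\mathcal G_{r'}\le C(r')^{-1/4}$, \eqref{density} gives $\PP^*(\mathcal Z_{r'})\le S^{-1/3}r^{\xi_3-1/4+o(1)}$. This is uniform in $r'$, $e_1$ and $e_2$.

Now condition the whole-plane curves up to the times $\tau_j(1)$, and map the remaining domain to $\DD$ with $\infty\mapsto0$. A covering touch with one coordinate in the past becomes a visit of type (ii) or (iii). By compactness finitely many touches suffice to cover the rectangle. So by Koebe's theorem, $Z(1,R)$ implies $\mathcal Z_{r'}$ with $r=C/R$, for all small $r'$. With \eqref{Smoment} we get $P_E(R)\le R^{-(\xi_3-1/4)+o(1)}$.

\subsection{The lower bound}
Fix $e_1,e_2$ and a small $a>0$. Put $r_0=r^a$, $r_1=r^{1-a}$ and $r_2=r^{1-2a}$. Consider the event that $\omega$ has three disjoint black crossings, two of which form a pair, and has no white crossing of any of the annuli
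\begin{equation}\label{annuli}
B_1\setminus B_{r_0},\qquad B_{r_2}\setminus B_{r_1},\qquad B_{r_1}\setminus B_r .
\end{equation}
Three black arms together with such a white crossing have probability at most $r^{(1-a)\xi_3+5a/4+o(1)}$. Since $\xi_3<\frac54$ by \cite{BN}, (P1) shows that our event has probability $r^{\xi_3+o(1)}$ as $\delta\to0$. Mark the minimal pair and switch colours. This gives an event of the same probability. Suppose that it occurs for infinitely many $\delta$. We claim that the limit satisfies the event $\mathcal E$ that
\[
[\tau_1(r_0),\tau_1(r_2)]\times[\tau_2(r_0),\tau_2(r_2)]
\]
is covered by touches of the curves stopped at $B_{r_1}$.

Consider an arc of $\eta^\delta_1$ without white touches. The hexagons of $\Omega$ on its white side are white in $\omega$. The same holds for the black side of an arc of $\eta_2^\delta$ without black touches. So no such arc crosses one of the annuli \eqref{annuli}. In particular $\eta_1$ has a white touch before $\tau_1(r_0)$ and does not visit $I_2$ afterwards, and similarly for $\eta_2$.

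Take $(s,t)$ in the rectangle. Let $w$ be the first white touch after time $s$ of $\eta_1$, and $b'$ the first black touch after time $t$ of $\eta_2$. They exist, with $s(w)\le\tau_1(r_1)$ and $t(b')\le\tau_2(r_1)$. If $t(w)<t$ or $s(b')<s$, then $(s,t)$ is covered as required.

Suppose that neither inequality holds. Let $b$ be the first black touch after time $t(w)$ of $\eta_2$. It exists because of the innermost annulus, and $s(b)\ge s(b')\ge s$. If $s(b)>s(w)$, replace $w$ by the last white touch before time $s(b)$ of $\eta_1$. There are now two cases.
\begin{itemize}
\item $s(w)<s(b)$ and $t(w)>t(b)$.
\item $\eta_1$ has no white touch strictly between $s(w)$ and $s(b)$, and $\eta_2$ has no black touch strictly between $t(w)$ and $t(b)$.
\end{itemize}
Since $w$ and $b$ share no coordinate, by (P2) the same case occurs for small $\delta$. The first case contradicts Lemma \ref{lem:min}. In the second, the white side of that arc of $\eta_1^\delta$ and the black side of that arc of $\eta_2^\delta$ form a circuit around $B_r$. In $\omega$ it is white except at the two touches, so $\omega\notin A_3^\delta(r)$. This proves the claim.

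Hence the chordal curve hits $B_r$ and satisfies $\mathcal E$ with probability at least $r^{\xi_3+o(1)}$. By the hitting estimate of Section \ref{sec:sle}, this probability is at most $Cr^{1/4}\E[\mathcal G_{r_1}1_{\mathcal E}]$. So $\PP^*(\mathcal E)\ge r^{\xi_3-1/4+o(1)}$ by \eqref{density}. Apply this to the whole-plane curves after the times $\tau_j(1)$, and average over $e_1,e_2$ by Fatou's lemma. With Koebe's theorem we obtain $P_E(r^{-(1-3a)}/C)\ge r^{\xi_3-1/4+o(1)}$. Let $a\to0$. \qed

\section{Change of time: Proof of Proposition \ref{prop:kpz}}\label{sec:kpz}

Let $\Phi_x$ be the average of $\Phi$ over $\partial B_x$. For $x\le1$ put $\mathsf T(x)=(x^{2+\gamma^2/2}e^{\gamma\Phi_x})^{3/4}$. Then
\begin{equation}\label{Tbm}
\log\mathsf T(x)=\log x+\sqrt{3/2}\,W_{\log(1/x)}
\end{equation}
for a standard Brownian motion $W$. The ratio $\area(B_x)/\mathsf T(x)^{4/3}$ is independent of $\mathsf T(x)$, and its law does not depend on $x$. It has a finite mean and all negative moments \cite{DS}.

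\begin{lemma}\label{lem:conc}
Fix $\ee,n,M>0$. Outside an event of probability $O(R^{-n})$,
\[
R^{-\ee}\,\mathsf T(x)\le\tau_j(x)\le R^\ee\,\area(B_x)^{3/4}
\]
for $j=1,2$ and all dyadic $x\in[R^{-M},1]$.
\end{lemma}

\begin{proof}
By symmetry and a union bound we may fix $x$ and take $j=1$. Outside a negligible event, $\mathsf T(x)$ and $\area(B_x)$ lie between fixed powers of $R$. So we only need to consider $O(\log R)$ dyadic times $t$. By (Q1), outside a negligible event, for each such $t$ a bubble of area at least $t^{4/3}R^{-\ee}$ has been cut off by time $t$. Bubbles cut off before $\tau_1(x)$ lie in $B_x$. This gives the upper bound.

For the lower bound fix a large integer $m$. By (Q1), outside a negligible event, for each such $t$ fewer than $m$ bubbles of area above $t^{4/3}R^{\ee/2}$ are cut off by time $t$. Next fix a small $a>0$ and put $d=xR^{-a}$. By the negative moments of $\area$, outside a negligible event, all discs of radius $d/C$ in $B_x\setminus B_{x/2}$ have area at least $\mathsf T(x)^{4/3}R^{-\ee/2}$. It remains to show that $m$ bubbles containing such discs are cut off before $\tau_1(x)$.

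By \eqref{density} and \eqref{Smoment} it is enough to bound the probability of failure for an ordinary SLE$_6$ started at radius $x/2$. Consider the first hitting times of circles spaced $Cd$ apart. At such a time, map the remaining domain to the half-plane. Send the tip to $0$, and send the point at distance $d$ radially outside the tip to $i$. If $C$ is large, the Beurling and Koebe estimates show that a fixed thin neighbourhood of $[0,2i]$ does not reach the next circle. By locality, the curve has a fixed positive probability of cutting off a bubble that contains a fixed disc about $i$ before it leaves this neighbourhood. There are $R^a/C$ trials. So the probability of fewer than $m$ successes decays faster than any power of $R$.
\end{proof}

Write $\beta=\xi_3-\frac14=\vt_*+\frac34\vt_*^2$. Since $\beta<1$, we have $\vt_*<\frac23$. The events $Z(x,y)$ are independent of $\Phi$.

\emph{Lower bound.} Let $v=1+\frac32\vt_*$. By \eqref{Tbm}, the event $\area(B_{1/R})^{3/4}\le R^{-v}$ has probability at least $R^{-(v-1)^2/3+o(1)}$. Intersect it with $Z(1/R,1)$ and with the event of Lemma \ref{lem:conc}. Then $\tau_j(1/R)\le R^{-v+\ee}$ and $\tau_j(1)\ge R^{-\ee}$, so $[R^{-v+\ee},R^{-\ee}]^2$ is covered. By scale invariance and Proposition \ref{prop:switch},
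\[
P_Q(R^{v-2\ee})\ge R^{-\beta-(v-1)^2/3+o(1)}=R^{-v\vt_*+o(1)}.
\]

\emph{Upper bound.} Apply Lemma \ref{lem:conc} with $R=T$. Take $M$ so large that $\area(B_{T^{-M}})^{3/4}\le T^{-2}$ outside an event of probability $O(T^{-n})$. Suppose that $[T^{-1-2\ee},T^{-2\ee}]^2$ is covered. Let $x$ be the smallest dyadic number with $\min_j\tau_j(x)\ge T^{-1-2\ee}$, and $y$ the largest with $\max_j\tau_j(y)\le T^{-2\ee}$. Outside a negligible event, $x/2$ and $2y$ lie in $[T^{-M-1},1]$, and
\[
\mathsf T(x/2)\le T^{-1-\ee},\qquad\area(B_{2y})^{3/4}\ge T^{-3\ee}.
\]
Moreover $Z(x,y)$ holds if $x\le y$.

By \eqref{Tbm}, $\E[(\mathsf T(z)/\mathsf T(x))^{\vt_*}]$ equals $(z/x)^\beta$ for $z\ge x$ and $(z/x)^{\vt_*-3\vt_*^2/4}$ for $z\le x$. Split $B_{2y}$ into dyadic annuli. Since $\frac34\vt_*<1$, subadditivity and Jensen's inequality, given the circle averages, yield
\[
\E\Big[\big(\area(B_{2y})^{3/4}/\mathsf T(x/2)\big)^{\vt_*}\Big]\le C\max(1,y/x)^\beta .
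\]
Put $P_E=1$ on $(0,1)$, and sum over the $O(\log^2T)$ values of $(x,y)$. By independence, Markov's inequality and Proposition \ref{prop:switch},
\[
P_Q(T)\le O(T^{-n})+CT^{-(1-2\ee)\vt_*}\sum_{x,y}P_E(y/x)\max(1,y/x)^\beta\le T^{-(1-2\ee)\vt_*+o(1)}.
\]
Letting $\ee\to0$ in both bounds proves Proposition \ref{prop:kpz}, and with it Theorem \ref{thm:main}. \qed

\begin{thebibliography}{99}
\bibitem{ADA} M. Aizenman, B. Duplantier and A. Aharony, Path-crossing exponents and the external perimeter in 2D percolation, \emph{Phys. Rev. Lett.} 83 (1999).
\bibitem{Bax} R. J. Baxter, \emph{Exactly solved models in statistical mechanics}, Academic Press, 1982.
\bibitem{BN} V. Beffara and P. Nolin, On monochromatic arm exponents for 2D critical percolation, \emph{Ann. Probab.} 39 (2011).
\bibitem{Be} J. Bertoin, \emph{L\'evy processes}, Cambridge University Press, 1996.
\bibitem{BT} A. Bytsko and J. Teschner, Quantization of models with non-compact quantum group symmetry: modular XXZ magnet and lattice sinh-Gordon model, \emph{J. Phys. A} 39 (2006).
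\bibitem{CN1} F. Camia and C. M. Newman, Two-dimensional critical percolation: the full scaling limit, \emph{Comm. Math. Phys.} 268 (2006).
\bibitem{CN2} F. Camia and C. M. Newman, Critical percolation exploration path and SLE$_6$: a proof of convergence, \emph{Probab. Theory Related Fields} 139 (2007).
\bibitem{DGLZ} H. Du, Y. Gao, X. Li and Z. Zhuang, Sharp asymptotics for arm probabilities in critical planar percolation, \emph{Comm. Math. Phys.} 405 (2024).
\bibitem{DMS} B. Duplantier, J. Miller and S. Sheffield, Liouville quantum gravity as a mating of trees, \emph{Ast\'erisque} 427 (2021). Numbering as in arXiv:1409.7055.
\bibitem{DS} B. Duplantier and S. Sheffield, Liouville quantum gravity and KPZ, \emph{Invent. Math.} 185 (2011).
\bibitem{GHM} E. Gwynne, N. Holden and J. Miller, An almost sure KPZ relation for SLE and Brownian motion, \emph{Ann. Probab.} 48 (2020).
\bibitem{JZ} J. L. Jacobsen and P. Zinn-Justin, Monochromatic path crossing exponents and graph connectivity in two-dimensional percolation, \emph{Phys. Rev. E} 66 (2002).
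\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner, One-arm exponent for critical 2D percolation, \emph{Electron. J. Probab.} 7 (2002).
\bibitem{LW} G. F. Lawler and B. M. Werness, Multi-point Green's functions for SLE and an estimate of Beffara, \emph{Ann. Probab.} 41 (2013).
\bibitem{LV} J. Lenells and F. Viklund, Schramm's formula and the Green's function for multiple SLE, arXiv:1701.03698.
\bibitem{MW} J. Miller and W. Werner, On the direct SLE-martingale approach to the integrability of Conformal Loop Ensembles, arXiv:2610.31648.
\bibitem{No} P. Nolin, Near-critical percolation in two dimensions, \emph{Electron. J. Probab.} 13 (2008).
\bibitem{NQSZ} P. Nolin, W. Qian, X. Sun and Z. Zhuang, Backbone exponent for two-dimensional percolation, arXiv:2309.05050.
\bibitem{Sm} S. Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, \emph{C. R. Acad. Sci. Paris} 333 (2001).
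\bibitem{SW} S. Smirnov and W. Werner, Critical exponents for two-dimensional percolation, \emph{Math. Res. Lett.} 8 (2001).
\bibitem{YF} X. Yang and P. Fendley, Non-local spacetime supersymmetry on the lattice, \emph{J. Phys. A} 37 (2004).
\bibitem{Za} Al. Zamolodchikov, On the thermodynamic Bethe ansatz equation in the sinh-Gordon model, \emph{J. Phys. A} 39 (2006).
\bibitem{Zh} D. Zhan, SLE loop measures, \emph{Probab. Theory Related Fields} 179 (2021).
\end{thebibliography}

\end{document}
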